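# The one-third law for infinite-Prandtl-number convection with vanishingly small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Rayleigh–Bénard convection at infinite Prandtl number between no-slip plates, in two or three dimensions. The temperature receives random kicks whose size may be any large negative power of the Rayleigh number. We prove that, for every initial temperature with values in $[0,1]$, almost surely $\mathrm{Nu}=\mathrm{Ra}^{1/3+o(1)}$. This is the exponent predicted by Malkus and Howard. The new part is the lower bound. It rests on a local theorem: an unstably stratified layer can stay nearly at rest only if the noise satisfies a linear constraint, whatever the surrounding fluid does.

## 1. Introduction

Let $d\in\{2,3\}$ and $\Lambda\ge1$. In the container $(\mathbb R/\Lambda\mathbb Z)^{d-1}\times(0,1)$, with coordinates $x=(y,z)$ and upward unit vector $e$, consider

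$$\partial_tT+u\cdot\nabla T=\Delta T,\qquad -\Delta u+\nabla p=\mathrm{Ra}\,Te,\qquad \nabla\cdot u=0. \tag{1}$$

The boundary conditions are $T=1$ at $z=0$, $T=0$ at $z=1$, and $u=0$ on both walls. Write $w=u\cdot e$. The Nusselt number $\mathrm{Nu}(t)$ is the average of $wT-\partial_zT$ over the container and over the times $[0,t]$.

### Previous results

Malkus [15] and Howard [11] argued that a conducting layer thicker than $\mathrm{Ra}^{-1/3}$ is unstable and cannot persist. This predicts $\mathrm{Nu}\sim\mathrm{Ra}^{1/3}$.

The upper bound is known. Constantin and Doering [5], Doering, Otto and Reznikoff [6], and Otto and Seis [17] proved it with successively smaller logarithmic corrections. Chanillo and Malchiodi [3] removed the correction.

The lower bound has remained open. It is, for example, a hypothesis in Seis's theorems on laminar boundary layers [18]. It fails for some solutions of (1), since the conducting state has $\mathrm{Nu}=1$, so some form of genericity is necessary. Adding noise to eliminate such unstable states was proposed in [4, 7].

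To my knowledge, the only unconditional lower bound that grows with $\mathrm{Ra}$ is due to Földes and Park [8]. They treat two dimensions, free-slip walls, and a white-in-time noise of amplitude $\sigma\le1$. For $\sigma^3\mathrm{Ra}$ sufficiently large, they prove that in expectation

$$\mathrm{Nu}-1\ge c\,(\sigma^3\mathrm{Ra})^{7/192}.$$

### New results

Let $\mathcal Q_j$ be the partition of the container obtained by dividing every side into $2^j$ equal parts. At each time $k\,\Delta t$, $k\ge0$, add to $T$ the kick

$$\zeta_k=\sum_{j=0}^{j_*}\sigma_j\sum_{Q\in\mathcal Q_j}\omega_{k,Q}\mathbf 1_Q,$$

where the $\omega_{k,Q}$ are independent and uniform on $[-1,1]$. Between kicks, (1) holds and the solution is smooth.

Fix any $B\ge2$. Assume that $\mathrm{Ra}^{1/3}\le2^{j_*}\le\mathrm{Ra}^B$, that $0\le\sigma_j\le\Delta t/\mathrm{Ra}$, and that one of the following holds.

* **(I)** $\Delta t\le\mathrm{Ra}^{-2/3}$, and all $\sigma_j$ equal some $\sigma\ge\mathrm{Ra}^{-B}$.
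* **(II)** $\Delta t=\mathrm{Ra}^{-2/3}$ and $\sigma_{j_*}\ge\mathrm{Ra}^{-B}$.

Noise of type (I) has no preferred length or time above its cutoffs, and the cutoffs may lie far below the boundary-layer scales. Type (II) includes independent round-off errors on a single fine grid.

**Theorem 1.** *Let $0<\epsilon<1/3$ and $\mathrm{Ra}\ge\mathrm{Ra}_0(\epsilon,B,\Lambda)$. For every initial temperature with values in $[0,1]$, almost surely*

$$\mathrm{Ra}^{1/3-\epsilon}\le\liminf_{t\to\infty}\mathrm{Nu}(t)\le\limsup_{t\to\infty}\mathrm{Nu}(t)\le C\,\mathrm{Ra}^{1/3}(\log\mathrm{Ra})^{2/3}.$$

The exponent does not depend on $B$. Kicks of size $\mathrm{Ra}^{-1000}$ suffice.

We also locate the temperature drop. Let $\mathsf k$ be the smooth probability density on $[0.9,1.1]$ fixed in Section 3. Let $m^-_\ell(t)$ and $m^+_\ell(t)$ be the horizontally averaged temperatures at distance $\ell$ from the bottom and the top wall, smoothed in the wall distance with the weight $\ell^{-1}\mathsf k(\cdot/\ell)$.

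**Theorem 2.** *Under the same assumptions there is $c=c(\epsilon,B)>0$ such that, almost surely, for every dyadic $\ell\in[\mathrm{Ra}^{-(1-\epsilon)/3},1/2]$,*

$$\limsup_{t\to\infty}\frac1t\int_0^t(m_\ell^--m_\ell^+)\,ds\le\mathrm{Ra}^{-c}.$$

Thus two layers of thickness at most $\mathrm{Ra}^{-1/3+o(1)}$ take up the whole imposed temperature difference.

We do not remove the $\epsilon$, and we make no claim about noise-free solutions or finite Prandtl number. Our boundary conditions and noise differ from those of [8].

### The idea

As in [8], we linearize about a frozen temperature profile and show that slow states are left quickly. The difficulty is that the flow is known to be slow only on average. Rare fast regions act on the slow ones through the nonlocal Stokes equation, and this action is much larger than the noise. In principle it could stabilize them, like a feedback control.

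We show that this cannot happen. In Lagrangian coordinates, all slow solutions that start from a given temperature stay locally near one linear space of polylogarithmic dimension. The accuracy of this approximation reaches the size of the noise. The number of unstable modes is a positive power of $\mathrm{Ra}$, so some combination of them is out of reach of the surrounding fluid. The noise must then nearly vanish in that direction, which is unlikely.

## 2. Averaged estimates

Put $H=\mathrm{Ra}^{1/3}$, and multiply lengths by $H$ and times by $H^2$. The container now has height $H$, and (1) holds with $\mathrm{Ra}$ replaced by $1$. The kick period is $t_*=H^2\Delta t\le1$. We have $\sigma_j\le t_*H^{-5}$ and $|\zeta_k|\le t_*H^{-4}$.

A bar denotes the horizontal average, and $\langle\cdot\rangle$ the average over $y$ and over $[0,t]$, where $t\ge H^4$. Let $\mathcal N=H^{-1}\int_0^H\langle wT-\partial_zT\rangle\,dz=\mathrm{Nu}/H$.

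**Lemma 3.** *We have $-1\le T\le2$, and*

$$\langle wT-\partial_zT\rangle(z)=\mathcal N+O(H^{-3}),\qquad\int_0^H\langle|\nabla T|^2\rangle\,dz=\mathcal N+O(H^{-3}). \tag{2}$$

*Proof.* Consider advection–diffusion with a divergence-free drift and zero boundary values. It contracts $L^\infty$, and it decays in $L^2$ at rate $\pi^2/H^2$. In unit time it maps $L^2$ to $L^\infty$, with a bound independent of the drift [16]. A kick of age $s$ has therefore been multiplied in sup norm by at most $\min(1,C_\Lambda H^{d/2}e^{-s/H^2})$. All kicks together contribute $O(H^{-2}\log H)$ to $T$, and the remainder lies in $[0,1]$.

For the first identity, average the temperature equation. The $z$-derivative of the flux is $O(H^{-4}+1/t)$. For the second, multiply the equation by $T$, integrate, and use the first identity at $z=0$. ∎

The next lemma uses the weight $1/z$ of [6]. That this weight also controls the horizontal velocity is an observation of Seis [18].

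**Lemma 4.** *At each time, $\mathcal I=\int_0^H\overline{wT}\,dz/z$ is nonnegative and*

$$\overline{|u|^2}(z)\le Cz^2\big(1+\log(H/z)\big)\,\mathcal I. \tag{3}$$

*For $\chi\in C_c^\infty(0,2)$ and $1\le\ell\le H/2$,*

$$\Big|\int\chi(z/\ell)\,\overline{wT}\,dz\Big|\le C_\chi\,\ell\,(\log H)\,\mathcal I. \tag{4}$$

*Proof.* The mean flow and the vertical vorticity vanish. For a horizontal Fourier mode of modulus $k>0$, the horizontal velocity therefore has modulus $|\hat w'|/k$. Moreover $(\partial_z^2-k^2)^2\hat w=k^2\hat T$, with $\hat w=\hat w'=0$ on the walls.

Write $\hat w=zf$, so that $f(0)=f(H)=f'(H)=0$. Integration by parts shows that the mode contributes to $\mathcal I$ the amount

$$\mathcal I_k=k^{-2}|f'(0)|^2+\int_0^Hz\big(k^{-2}|f''|^2+2|f'|^2+k^2|f|^2\big)\,dz.$$

Integrating down from $H$ gives $|f|^2+k^{-2}|f'|^2\le\log(H/z)\,\mathcal I_k$. Integrating up from $0$ then gives $k^{-2}|f|^2\le z^2(1+\log(H/z))\,\mathcal I_k$. Summing over the modes proves (3).

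The mode contributes to the integral in (4) the quantity $k^{-2}$ times the $L^2$ product of $(\partial_z^2-k^2)\hat w=zf''+2f'-k^2zf$ and $(\partial_z^2-k^2)(\chi(\cdot/\ell)\hat w)$. By the bounds above, each factor has squared norm at most $C_\chi k^2\ell(\log H)\mathcal I_k$ on the support of $\chi(\cdot/\ell)$. This proves (4). ∎

**The upper bound in Theorem 1.** Estimate the integrand of $\langle\mathcal I\rangle$ by (3) for $z<1$ and by (2) for $z>1$. This gives

$$\langle\mathcal I\rangle\le C(\langle\mathcal I\rangle\log H)^{1/2}+C(1+\mathcal N)\log H,$$

so $\langle\mathcal I\rangle\le C(1+\mathcal N)\log H$. Next, average the first identity in (2) over $0<z<r=(\log H)^{-2/3}$. We get $\mathcal N\le C/r+Cr(\langle\mathcal I\rangle\log H)^{1/2}$. Hence $\mathcal N\le C(\log H)^{2/3}$, as claimed. We also obtain

$$\langle\mathcal I\rangle\le C\log^2H,\qquad\int_0^{\min(\ell,H)}\langle|u|^2\rangle\,dz\le C\ell^3\log^3H\quad(\ell\ge1). \tag{5}$$

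## 3. Reduction to a local instability theorem

Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,0.9]$ and $\theta(1+z)+\theta(1-z)=\pi/2$. Put

$$\mathsf k=(\sin^2\theta)',\qquad\phi(z)=\sin\theta(2z)\cos\theta(z).$$

Then $\mathsf k$ is symmetric about $1$, the function $\phi$ is supported in $[0.45,1.1]$, and $(\phi^2)'(z)=2\mathsf k(2z)-\mathsf k(z)$. Fix also a probability density $\mu\in C_c^\infty((-\frac12,\frac12)^{d-1})$.

Given a length $L\le H/2$, a kick time $t_0$ and a horizontal position $y_0$, set

$$x=(y_0,0)+Lx',\qquad t=t_0+t'/L,\qquad u=L^2u'.$$

Dropping primes, we have between kicks

$$\partial_tT+u\cdot\nabla T=\kappa\Delta T,\qquad-\Delta u+\nabla p=Te,\qquad\nabla\cdot u=0,\qquad\kappa=L^{-3}. \tag{6}$$

The domain is $\Sigma=\mathbb R^{d-1}\times(0,h)$ with $h=H/L\ge2$, and the horizontal period is $\lambda=\Lambda h\ge2$. Define

$$\Omega_r=\Sigma\cap(-r,r)^d,\qquad R=L^{1/20},\qquad K=L^{1/80000}.$$

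Call the solution **slow** if $\int_0^K\int_{\Omega_R}|u|^2\le L^{-1/2}$.

Let $T_*$ be the temperature just before the kick at time $0$. Its local profile and its **drop** are

$$S(z)=\int T_*(y,z)\mu(y)\,dy,\qquad\mathcal D=\int S\,(\phi^2)'\,dz.$$

The average of $\mathcal D$ over $y_0$ is $m^-_{L/2}-m^-_L$, with lengths in the units of Section 2.

Let $\zeta(t)$ be the sum of the kicks in $[0,t]$. Split $T=T^\circ+b$, where $T^\circ$ solves the first equation of (6) with the actual velocity $u$, initial value $T_*$, the original boundary values, and no kicks. Let $\|b\|_{\rm ul}$ be the supremum of the $L^{12}$ norms of $b$ over unit cubes.

**Proposition 5.** *For each $M\ge1$ there is $\delta\in(0,1)$ such that the following holds for all large $L$, uniformly in $h,\lambda\ge2$. Let $|T_*|\le2$, $\mathcal D\ge L^{-\delta}$ and $\beta\in[L^{-M},L^{-1}]$. Then there are a function $\psi$ on $[0,K]\times\Sigma$ and a $\lambda$-periodic function $\varphi(x)$, supported in $[-\frac12,\frac12]^{d-1}\times[0,2]$ modulo the period, with*

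$$\sup_t\|\psi(t)\|_{L^1}\le1,\qquad\|\varphi\|_{C^1}\le1,\qquad\iint\psi\varphi\ge K^{-1}. \tag{7}$$

*They do not depend on the kicks. Every finite sequence of bounded periodic kicks for which the solution is slow and $\int_0^K\|b\|_{\rm ul}^2\,dt\le\beta^2$ satisfies*

$$\Big|\iint\psi\,\zeta\Big|\le K^{-20}\beta. \tag{8}$$

This deterministic statement is proved in Section 4. We first deduce the theorems from it. Take $M=15B/\epsilon$.

**Lemma 6.** *Let $H^\epsilon\le L\le H/2$. Conditionally on the past before $t_0$, if $\mathcal D\ge2L^{-\delta}$, then the solution is slow with probability at most $3K^{-2}$.*

*Proof. Case (I).* We use only $\mathcal D\ge L^{-\delta}$ and $\sigma\ge\mathrm{Ra}^{-5B}$. Let $N$ be the number of kicks in $[0,K]$, and let $\beta=K^2\sigma\sqrt N$. Since $\sigma N\le2H^{-5}$, we have $\beta\in[L^{-M},L^{-1}]$.

Let $q=\log H\ge12$. Let $\|\cdot\|_q$ be the $L^q$ norm with respect to probability times normalized volume on a period cell. Between kicks, $\|b\|_q$ does not increase. Each kick is symmetric and independent of the past. The two-point inequality [2]

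$$\big(\tfrac12|a+a'|^q+\tfrac12|a-a'|^q\big)^{2/q}\le a^2+(q-1)a'^2$$

and Minkowski's inequality therefore show that a kick increases $\|b\|_q^2$ by at most $q(j_*+1)^2\sigma^2$. The volume of the cell raised to the power $1/q$ is bounded. Hence $\mathbb E\|b(t)\|_{\rm ul}^2\le C\sigma^2N\log^3H$, with $C=C(B,\Lambda)$. By Markov's inequality, the hypothesis on $b$ in Proposition 5 fails with probability at most $K^{-2}$.

Write $\iint\psi\zeta=\mathbf c\cdot\omega$, where $\omega$ is the vector of kick coefficients. We bound $|\mathbf c|$ from below. Choose a level of boxes of height comparable to $K^{-3}$. Let $N'\ge1$ be the number of kicks in $[0,K^{-3}]$, so that $N\le2K^4N'$. For these kicks and boxes, let $\omega^*_{k,Q}$ be the value of $\varphi$ at the centre of $Q$. Set all other entries of $\omega^*$ to zero.

The corresponding $\zeta(t)$ equals $\sigma N'(\varphi+O(K^{-3}))$ for $t\ge K^{-3}$, and is bounded by $\sigma N'$ at all times. By (7), $\mathbf c\cdot\omega^*\ge\sigma N'/(2K)$. Also $|\omega^*|^2\le CN'K^9$. Thus $|\mathbf c|\ge K^{-8}\sigma\sqrt N$.

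By Ball's cube-slicing theorem [1], the density of $\mathbf c\cdot\omega$ is at most $1/|\mathbf c|$. So (8) has probability at most $2K^{-10}$, and the solution is slow with probability at most $2K^{-2}$.

*Case (II).* The interval $[0,K]$ contains only the kick at time $0$. Add to it an independent kick of type (I) with $\sigma=\mathrm{Ra}^{-5B}$. This amounts to shifting the coefficients of the finest boxes. It changes the law of the kick in total variation by at most

$$2^{dj_*}(j_*+1)\sigma/\sigma_{j_*}\le H^{-1}.$$

Now condition on the original kick and absorb it into $T_*$. The drop is still at least $L^{-\delta}$, and the argument of case (I) applies. ∎

**Proof of Theorem 2.** Use the units of Section 2. Fix $L=2^{-i}H\in[H^\epsilon,H/2]$. Let $t_1\in[1,2]$ be a multiple of $t_*$, and perform the rescaling above at each time $t_0=kt_1$ and each position $y_0$. The time windows have length $K/L<1$, so they are disjoint.

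By (5), the long-run average of the rescaled integral $\int_0^K\int_{\Omega_R}|u|^2$ over $k$ and $y_0$ is at most

$$CL^{-3-d}(RL)^{d-1}(RL)^3\log^3H\le CL^{-3/4}\log^3H.$$

So the long-run fraction of pairs $(k,y_0)$ that are not slow is at most $CL^{-1/4}\log^3H$.

Let $Y_k\in[0,1]$ be the fraction of positions $y_0$ that are slow and have $\mathcal D\ge2L^{-\delta}$. By Lemma 6 and the strong law for bounded martingale differences, the long-run average of $Y_k$ is almost surely at most $3K^{-2}$.

Since $\mathcal D$ is bounded, the long-run average of $m^-_{L/2}-m^-_L$, sampled just before the times $kt_1$, is at most

$$2L^{-\delta}+CK^{-2}+CL^{-1/4}\log^3H.$$

Between kicks,

$$\frac{d}{dt}m_\ell^-=\ell^{-2}\int\mathsf k'(z/\ell)\,\overline{wT}\,dz+O(\ell^{-2}).$$

By (4) and (5), the mean total variation of $m^-_\ell$ per unit time, kicks included, is at most $C\ell^{-1}\log^3H$. We may therefore pass from sampled averages to time averages. The long-time average of $m^-_{L/2}-m^-_L$ is at most $H^{-c}$, with $c=c(\epsilon,B)>0$.

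The symmetry $(z,T)\mapsto(H-z,1-T)$ gives the same bound for $m_L^+-m^+_{L/2}$. Sum over the $O(\log H)$ dyadic scales and use $m^-_{H/2}=m^+_{H/2}$. ∎

**The lower bound in Theorem 1.** Take $\ell=2^{-i}H\in[H^\epsilon,2H^\epsilon)$. By Theorem 2, the boundary conditions, the Cauchy–Schwarz inequality and (2), almost surely for large $t$,

$$\tfrac12\le\langle1-m_\ell^-\rangle+\langle m_\ell^+\rangle\le C\ell^{1/2}(\mathcal N+H^{-3})^{1/2}.$$

Hence $\mathrm{Nu}=H\mathcal N\ge cH^{1-\epsilon}\ge\mathrm{Ra}^{1/3-\epsilon}$. ∎

## 4. Proof of Proposition 5

Fix $T_*$ and $\beta$. Call a solution **admissible** if it is slow and $\int_0^K\|b\|_{\rm ul}^2\le\beta^2$.

### 4.1 Parameters and standard estimates

In this section $C$ is an absolute constant, while constants in $\lesssim$ may depend on $M$. Let $\eta=L^{-1/200}=K^{-400}$. Let $W_0=L^{c_0}$, where the absolute constant $c_0>0$ is so small that each of the finitely many powers $W_0^C$ below is at most $K^{1/2}$. Set

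$$m=\lceil400M\rceil,\qquad W_{j+1}=W_j^{1/48},\qquad n=\lfloor W_{m+1}^{1/5}\rfloor,\qquad\tau=n^5,\qquad\gamma=n^{-4}.$$

Choose $\delta>0$ with $L^\delta\le n$, so that $\mathcal D\ge1/n$.

The numbers $W_j$ and $n$ grow like fixed powers of $L$, so they absorb constants depending on $M$. The number $e^{-\gamma\tau}$ is smaller than every power of $L$. We work on the time interval $[0,\tau]$. The letter $W$ denotes one of $W_0,\dots,W_m$, and $W'=W^{1/48}\ge\tau$.

We use four standard estimates.

**(E1)** If $-\Delta v+\nabla\pi=f$ and $\nabla\cdot v=0$ in $\Omega_{r+1}$, with $v=0$ on the walls and $r\ge2$, then for $2\le q<\infty$

$$\|v\|_{W^{2,q}(\Omega_r)}+\|\nabla\pi\|_{L^q(\Omega_r)}\le C_q\big(\|v\|_{L^2(\Omega_{r+1})}+\|f\|_{L^q(\Omega_{r+1})}\big).$$

This is local interior and boundary regularity [9, Ch. IV], [12], summed over unit balls.

**(E2)** Let $D$ be a horizontally periodic slab whose period and height lie in $[2,2W]$. Let $0<\alpha\le\frac12$ and $\int_D g=0$. The no-slip solution of $-\Delta v+\nabla\pi=\nabla\cdot F+f$, $\nabla\cdot v=g$, $\int_D\pi=0$ satisfies

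$$\|(\nabla v,\pi)\|_{C^\alpha}\le C_\alpha W^C\|(F,g,f)\|_{Y_\alpha},\qquad Y_\alpha=C^\alpha\times C^\alpha\times L^6.$$

If $F=g=0$, then also $\|v\|_{H^2}\le W^C\|f\|_{L^2}$. These bounds combine the energy estimate, whose constants are polynomial in $W$, with (E1) and the local Schauder estimates of [10].

**(E3)** Consider a bounded solution of a divergence-form uniformly parabolic equation on a unit cylinder, with coefficients that are $C^{1/2}$ in space and time. Its gradient is bounded in $C_x^{1/2}$ on the half cylinder. The same holds up to a flat boundary on which the solution is constant [14, Ch. IV].

**(E4)** Let $e^{t\Delta}$ be the Dirichlet heat semigroup on $\Sigma$. For $0<\alpha'<\alpha\le\frac12$, $|t|\le1$ and $|\arg t|\le\pi/6$,

$$\|\nabla e^{t\Delta}\|_{L^\infty\to C^{1/2}}\lesssim|t|^{-3/4},\qquad\|\nabla e^{t\Delta}\nabla\cdot\|_{C^\alpha\to C^{\alpha'}}\lesssim|t|^{-1+(\alpha-\alpha')/2}.$$

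Both follow from the Gaussian kernel by reflection. For the second, reflect the normal component of the vector field evenly and the others oddly. The $i$-th component remains Hölder in $x_i$, and the $x_i$-derivative of the kernel has zero integral in $x_i$.

### 4.2 Lagrangian form

Let $X(t)$ be the flow of $u$. It preserves volume and fixes the walls pointwise. Let $P'=S$, and put

$$\xi=X-\mathrm{id},\qquad v=\partial_t\xi=u\circ X,\qquad\pi=p\circ X-P(z)-c(t),$$

$$\Theta=T^\circ\circ X,\qquad\Gamma=\kappa^{7/8}\nabla\Theta,\qquad Z=(\nabla v,\pi),\qquad U=(Z,\Gamma).$$

**Lemma 7.** *For an admissible solution and a suitable $c(t)$, we have on $[0,\tau]\times\Omega_{W_0}$*

$$\|u\|_{L^2_tL^\infty}+\|\xi\|_{L_t^\infty C^{1,1/2}}+\|Z\|_{L^2_tC^{1/2}}+\|U\|_{L^1_tC^{1/2}}\le\eta.$$

*Proof.* Let $a(t)=\|u(t)\|_{L^2(\Omega_R)}+\|b(t)\|_{\rm ul}$, so that $\|a\|_{L^2_t}\le2L^{-1/4}$. Let $\tilde p=p-P$. Since $|T^\circ|\le2$, (E1) with $q=12$ gives, on $\Omega_{3W_0}$,

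$$\|u\|_{C^{1,3/4}}+[\tilde p]_{C^{3/4}}\le W_0^C(1+a).$$

We have $\nabla\tilde p=\Delta u+(T-S)e$. Test the horizontal components with a mollifier of radius $r\ll1$. Together with the Hölder bound, this shows that the oscillation of $\tilde p$ on each horizontal slice of $\Omega_{2W_0}$ is at most

$$W_0^C\big(r^{3/4}+r^{-4}(a+L^{-1/4})\big). \tag{9}$$

Next test the vertical component with $\mu(y)\varrho(z)$, where $\varrho$ is a mollifier of radius $r$ supported in $(0,h)$. The definition of $S$ and the equation for $T^\circ$ give

$$\Big|\int(T^\circ(t)-S)\mu\varrho\Big|=\Big|\int(T^\circ(t)-T_*)\mu\varrho\Big|\le W_0^Cr^{-3}L^{-1/4}.$$

So (9) also bounds the oscillation of $z\mapsto\int\tilde p\,\mu\,dy$. It therefore bounds $|\tilde p-c(t)|$ for a suitable $c(t)$. Interpolation gives, on $\Omega_{2W_0}$,

$$\|u\|_{C^{1,1/2}}+\|\tilde p-c(t)\|_{C^{1/2}}\le W_0^C\big(r^{1/4}+r^{-5}(a+L^{-1/4})\big).$$

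For $r=L^{-1/24}$, the right side has $L^2_t$ norm at most $W_0^CL^{-1/96}$. Gronwall's inequality yields the same bound for $\xi$ in $L^\infty_tC^{1,1/2}$ and for $v$ in $L^2_tC^{1,1/2}$, on $\Omega_{W_0+1}$.

We have $\pi=(\tilde p-c)\circ X+(P\circ X-P)$. The last term is uniformly Lipschitz and is bounded by $2|\xi|$. Hence $\|\pi\|_{L^2_tC^{1/2}}\le W_0^CL^{-1/192}$.

Finally, let $A$ be the cofactor matrix of $(\partial_jX_i)$, and let $G=A^{\mathsf T}A$. Eulerian derivatives become $A_{ij}\partial_j$, so

$$\partial_t\Theta=\kappa\nabla\cdot(G\nabla\Theta)=\kappa^{1/8}\nabla\cdot(G\Gamma),\qquad\Theta(0)=T_*. \tag{10}$$

The matrix $G$ is $C^{1/2}$ in time, because $\partial_tG\in L^2_tL^\infty$. Apply (E3) on cylinders of radius $\sqrt{\kappa t}$ over the times $[t/2,t]$. This gives $\|\Gamma(t)\|_{C^{1/2}}\le C\kappa^{1/8}t^{-3/4}$. All the resulting bounds are $o(\eta)$. ∎

The Piola identity $\partial_jA_{ij}=0$ and the relation $A_{ij}\partial_jX_d=\delta_{id}$ give

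$$\partial_j(A_{ij}P)=A_{id}S=S\delta_{id}-SA_{ij}\partial_j\xi_d.$$

Using this and the time integral of (10), the Stokes system becomes

$$-\Delta v+\nabla\pi-S\nabla\xi_d=\nabla\cdot F+f+(T_*-S)e+(b\circ X)e,\qquad\nabla\cdot v=g, \tag{11}$$

where

$$F_{ij}=(G-I)_{jk}\partial_kv_i-(A-I)_{ij}\pi+\delta_{id}\,\kappa^{1/8}\int_0^t(G\Gamma)_j\,ds,$$

$$g=-(A-I)_{ij}\partial_jv_i,\qquad f=S(A-I)\nabla\xi_d.$$

The entries of $A-I$ and $G-I$ are polynomials in $\nabla\xi$ without constant term.

### 4.3 Low-dimensional approximation

For a Banach space $Y$, let $L^q_\gamma Y$ have the norm $\|e^{-\gamma t}f\|_{L^q(0,\tau;Y)}$. Given a family of $Y$-valued functions $f$ of time, write

$$f\prec\rho\quad\text{in }Y$$

if there is one subspace $V\subset Y$, **common to the whole family**, such that

$$\dim V\le(\log L)^{C_M},\qquad\int_0^\tau e^{-\gamma t}\operatorname{dist}(f(t),V)\,dt\lesssim\rho.$$

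Our families are indexed by the admissible solutions. We only use accuracies $\rho\ge\rho_*:=\eta\beta$. No time regularity is required of the approximating function.

The relation is preserved by sums. It is preserved by a fixed bounded operator on $Y$, and by a scalar integral operator in time that is bounded on $L^1_\gamma$. In both cases $\rho$ is multiplied by the operator norm. We need two further rules.

**Lemma 8 (products).** *If $U\prec\rho$ in $C^\alpha(\Omega_W)$, where $\alpha\le\frac12$, then $(F,g,f)\prec W^C\eta\rho$ in $Y_\alpha(\Omega_W)$, and $(G-I)\Gamma\prec\eta\rho$ in $C^\alpha(\Omega_W)$.*

*Proof.* Let $V$ be a space of scalar functions that approximates all components of $U$. Since $\nabla\xi=\int_0^t\nabla v$, the components of $\nabla\xi(t)$ lie within distance $\lesssim e^{\gamma t}\rho$ of $V$.

Let $V^k$ be the span of $k$-fold products of elements of $V$. Its dimension is at most $(\dim V)^k$. Since $C^\alpha$ is an algebra,

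$$\operatorname{dist}(f_1\cdots f_k,V^k)\le C_k\sum_i\operatorname{dist}(f_i,V)\prod_{j\ne i}\|f_j\|.$$

Every nonlinear monomial that occurs has between two and five factors. At most one comes from $U$, and the others come from $\nabla\xi$. By Lemma 7, the weighted integral of its distance to $V^k$ is $\lesssim\eta\rho$ if it contains a factor from $U$, and $\lesssim\tau\eta\rho$ otherwise.

Multiplication by $S$ is a fixed operator. The only linear term is $\kappa^{1/8}\int_0^t\Gamma$, and $\kappa^{1/8}\le\eta$. ∎

**Lemma 9 (analytic kernels).** *Let $k(r)$, $0<r<\tau$, be a fixed Banach-space-valued function. Suppose it extends holomorphically to each disc of centre $r$ and radius $\frac12\min(r,\tau-r)$, with norm at most $L^Cr^{c-1}$ there, where $c=c(M)\in(0,1]$. Then for each fixed $l$ there is $\tilde k$, with values in a space of dimension $O(\log^2L)$, such that $\|k-\tilde k\|_{L^1(0,\tau)}\le L^{-l}$.*

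*Suppose further that $k$ is operator-valued. Let $\mathcal K$ have kernel $k(t-s)\mathbf 1_{s<t}$ or $k(\tau+t-s)\mathbf 1_{s>t}$, multiplied by a scalar of modulus at most $e^{\gamma(t-s)}$. If $f\prec\rho$ and $\|f\|_{L^1_\gamma}\le L^C$, then $\mathcal Kf\prec(1+\|k\|_{L^1})\rho$.*

*Proof.* Set $\tilde k=0$ within distance $L^{-l'}$ of the endpoints, with $l'$ large. Cover the rest by $O(\log L)$ intervals, each of length at most a quarter of its distance to the endpoints. On each interval take a Taylor polynomial of degree $O(\log L)$. Cauchy's estimates give the first claim.

For the second, replace $k$ by $\tilde k$. For large $l$ the error is at most $\rho_*$. The new operator maps $V$-valued functions to functions with values in the sum of the images of $V$ under the Taylor coefficients. ∎

### 4.4 The linear problem

The initial value problem for the linear part of (11) is exponentially unstable. We instead invert $\partial_t$ under the boundary condition

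$$x(0)+e^{-\gamma\tau}x(\tau)=0. \tag{12}$$

The inverse is

$$Jv(t)=\int_0^tv\,ds-\frac1{1+e^{\gamma\tau}}\int_0^\tau v\,ds.$$

It has norm at most $\tau$ on $L^1_\gamma$ and on $L^2_\gamma$. For admissible solutions, Lemma 7 shows that $\xi-Jv$ is smaller than every power of $L$. This step uses that the solution stays slow until time $\tau$.

Consider, with $v=0$ on the walls, the problem

$$-\Delta v+\nabla\pi-S\nabla Jv_d=\nabla\cdot F+f,\qquad\nabla\cdot v=g. \tag{13}$$

For a divergence-free test field $\Psi$ that vanishes on the walls, and is periodic or compactly supported, we have

$$\int S\,\nabla v_d\cdot\Psi=\int S\,\nabla\cdot(v_d\Psi)=\int S\,\partial_z(v_d\Psi_d). \tag{14}$$

Let $D$ be the periodic slab of height $\min(h,W)$ with the following period: $W$ if $\lambda>W$, and a multiple of $\lambda$ in $[W,2W]$ otherwise. Its centred fundamental box $D^\circ$ lies in $\Omega_W$.

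Let $\mathcal H$ be the space of divergence-free fields in $H_0^1(D)$, with product $(v,v')=\int\nabla v:\nabla v'$. Let $\mathcal Lv$ be the Stokes velocity in $D$ for the force $S\nabla v_d$. By (14), $\mathcal L$ is self-adjoint on $\mathcal H$, and

$$(\mathcal Lv,v)=\int S\,\partial_z(v_d^2),\qquad\|\mathcal L\|\le CW. \tag{15}$$

Define

$$E(r)=e^{r(\mathcal L-\gamma)}\big(1+e^{\tau(\mathcal L-\gamma)}\big)^{-1}.$$

By the spectral theorem, $E$ is holomorphic and has norm at most $1$ on the strip $0\le\operatorname{Re}r\le\tau$. The low numerical rank of this kernel is familiar in many-body physics [13]. The solution of $\dot x=\mathcal Lx+f$ in $\mathcal H$ under (12) is

$$\mathcal Gf(t)=\int_0^te^{\gamma(t-s)}E(t-s)f(s)\,ds-\int_t^\tau e^{\gamma(t-s)}E(\tau+t-s)f(s)\,ds. \tag{16}$$

On $\mathcal H$-valued functions we therefore have

$$(1-\mathcal LJ)^{-1}=1+\mathcal L\mathcal G,\qquad J(1-\mathcal LJ)^{-1}=\mathcal G. \tag{17}$$

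**Lemma 10 (a particular solution).** *There is a linear map $\mathcal R$ that sends data $\mathcal F=(F,g,f)$ on $\Omega_W$ to $(\nabla v,\pi)$, where $(v,\pi)$ solves (13) in $\Omega_{W/8}$. Its norm from $L^q_\gamma Y_\alpha$ to $L^q_\gamma C^\alpha$ is at most $W^C$ for $q=1,2$. If $\mathcal F\prec\rho$ and $\|\mathcal F\|_{L^1_\gamma Y_\alpha}\le W^C$, then $\mathcal R\mathcal F\prec W^C\rho$.*

*Proof.* Transfer the data to $D$ as follows. Restrict $f$ to $D^\circ$. Multiply $F$ and $g$ by a horizontal cutoff that equals $1$ for $|y|_\infty\le W/8$ and is supported in $|y|_\infty<W/4$. Correct the mean of $g$ with a fixed bump supported outside $\Omega_{W/8}$.

Let $v^0(t)$ be the Stokes velocity for these data. We must solve $v=v^0+\mathcal Tv$, where $\mathcal T=\mathcal LJ$. Since $\mathcal Tv^0$ is $\mathcal H$-valued, (17) gives the solution

$$v=v^0+\mathcal Tv^0+\mathcal T^2v^0+\mathcal T^2(1+\mathcal L\mathcal G)\mathcal Tv^0.$$

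By (E2), $\mathcal L$ maps $H^1$ to $H^2\subset W^{1,6}$, and maps $W^{1,6}$ to $C^{1,1/2}$, with norms at most $W^C$. This bounds $v$ in $L^q_\gamma C^{1,\alpha}$. The pressure is obtained from (E2) with the additional force $S\nabla Jv_d$.

Every operator used is a fixed spatial operator, or $J$, or $\mathcal G$. Lemma 9 applies to $\mathcal G$, which gives the last claim. ∎

The next lemma limits what the surrounding fluid can do.

**Lemma 11 (homogeneous solutions).** *Consider the family of all solutions of (13) in $\Omega_{W/8}$ with zero data and with $\|Z\|_{L^2_\gamma L^\infty}\le W^C$, where $Z=(\nabla v,\pi)$. Then $Z\prec\rho_*$ in $C^{1/2}(\Omega_{W'})$.*

*Proof. Step 1: high horizontal derivatives are small.* The functions $e^{st}$ with $s\in\gamma+\frac{i\pi}\tau(2\mathbb Z+1)$ form an orthogonal basis of $L^2_\gamma$, and $Je^{st}=e^{st}/s$. Each coefficient of $(v,\pi)$ in this basis solves

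$$s(-\Delta v+\nabla\pi)=S\nabla v_d,\qquad\nabla\cdot v=0.$$

Since $|s|\ge1/\tau$, (E1) gives $\|v\|_{H^2(\Omega_r)}\le C\tau\|v\|_{H^1(\Omega_{r+1})}$. Horizontal derivatives of $v$ solve the same problem.

Let $\partial=\partial_j$ be a horizontal derivative, and let $\chi\ge0$ be a cutoff on $\mathbb R^d$ at scale $W$. The field

$$\Psi=\partial(\chi v)-(\nabla\chi\cdot v)e_j$$

is divergence-free and vanishes on the walls. Test the equation for $\partial v$ with the complex conjugate of $\Psi$, and use (14). We obtain

$$\Big|s\int\chi|\nabla\partial v|^2-\int S\,\partial_z\big(\chi|\partial v_d|^2\big)\Big|\lesssim\frac{1+|s|}W\|v\|_{H^2}\|v\|_{H^1},$$

with norms taken on the support of $\chi$.

Both integrals on the left are real, and $1+|s|\le C\tau|\operatorname{Im}s|$. Taking imaginary parts gives $\|\nabla\partial v\|_{L^2}\lesssim\tau W^{-1/2}\|v\|_{H^1}$, with the left norm on a smaller box than the right one. Since $\tau\le W^{1/4}$, applying this twice gives $\|\nabla_y^2v\|_{H^1}\lesssim W^{-1/4}\|v\|_{H^1}$.

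Iterate on nested boxes between $\Omega_{W/8}$ and $\Omega_{W/16}$, and sum over $s$ by Parseval's identity. Then apply (E1) with $q=2$ and with $q=6$. For every fixed $k\ge1$ this yields

$$\|\nabla_y^kZ\|_{L^1_\gamma C^{1/2}(\Omega_{W'})}\le C_kW^{C-k/8}. \tag{18}$$

*Step 2: horizontal derivatives determine the rest.* Write $v=(v_y,v_d)$. The equations give

$$\partial_z^2v_d=-\partial_z\nabla_y\cdot v_y,\qquad\partial_z^2v_y=-\Delta_yv_y+\nabla_y\pi-SJ\nabla_yv_d,\qquad\partial_z\pi=\Delta v_d-SJ\nabla_y\cdot v_y.$$

Also $\nabla_yv=\int_0^z\nabla_y\partial_zv$. Hence on $\Omega_{W'}$

$$\nabla Z=B_1\nabla_yZ+B_2J\nabla_yZ,$$

where $B_1,B_2$ are fixed operators on $L^\infty$ of norm at most $CW'$.

A function on the box $\Omega_{W'}$ is recovered from its gradient, up to a constant, by a linear operator $L^\infty\to C^{1/2}$ of norm at most $CW'$. To construct it, rescale to the unit cube, reflect, and apply $\Delta^{-1}\nabla\cdot$ on the torus.

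It follows that $\nabla_yZ\prec\rho$ implies $Z\prec\tau W'^2\rho$, for any $\rho>0$. The same holds with $\nabla_y^iZ$ in place of $Z$, and $\tau W'^2\le W^{1/16}$. Start from (18) with the subspace $\{0\}$ and descend $k$ times. We obtain $Z\prec W^{C-k/16}$. Now take $k$ large, depending on $M$. ∎

### 4.5 Iteration down to the size of the noise

We return to admissible solutions. Let $Z^b=\mathcal R(0,0,(b\circ X)e)$, and let $v^b$ be the corresponding velocity on $D$. Since $X$ preserves volume, $\|Z^b\|_{L^1_\gamma C^{1/2}}\le W^C\beta$.

**Lemma 12.** *Let $0<\alpha'<\alpha\le\frac12$ depend only on $M$, and let $\rho\ge\beta$. If $U\prec\rho$ in $C^\alpha(\Omega_W)$, then*

$$(Z-Z^b,\Gamma)\prec W^C\eta\rho\quad\text{in }C^{\alpha'}(\Omega_{W'}).$$

*Proof.* Write (11) in the form (13). Apart from $(b\circ X)e$, the data have three parts:

* the terms $(F,g,f)$, which are $\prec W^C\eta\rho$ by Lemma 8;
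* the fixed force $(T_*-S)e$, which adds one dimension;
* the force $S\nabla(\xi-Jv)_d$, which is smaller than every power of $L$.

By Lemma 7, the full data $\mathcal F$ have norm at most $W^C$ in $L^2_\gamma Y_\alpha$. Lemma 10 gives $\mathcal R\mathcal F-Z^b\prec W^C\eta\rho$. Lemma 11 gives $Z-\mathcal R\mathcal F\prec\rho_*$. This proves the claim for $Z-Z^b$.

For $\Gamma$, let $\Theta_1=\Theta-(1-z/h)$. It vanishes on the walls, and by (10)

$$(\partial_t-\kappa\Delta)\Theta_1=\kappa^{1/8}\nabla\cdot\big((G-I)\Gamma\big).$$

Take a cutoff $\chi$ supported in $(-W,W)^d$ and equal to $1$ on $\Omega_{W/2}$. Duhamel's formula for $\chi\Theta_1$ gives, on $\Omega_{W'}$,

$$\Gamma(t)=\kappa^{7/8}\big(\nabla e^{\kappa t\Delta}(\chi\Theta_1(0))-e/h\big)+\int_0^t\kappa\nabla e^{\kappa(t-s)\Delta}\nabla\cdot\big(\chi(G-I)\Gamma\big)(s)\,ds+\text{remainder}.$$

The remainder comes from sources on the support of $\nabla\chi$. By Gaussian decay it is $O(L^Ce^{-c/(\kappa\tau)})$ in $C^1$.

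The first term depends only on $T_*$. By (E4) and the first part of Lemma 9, it is $\prec\rho_*$.

By (E4), the kernel in the second term satisfies the hypothesis of Lemma 9 as a map $C^\alpha\to C^{\alpha'}$, and its $L^1$ norm is $\lesssim(\kappa\tau)^{(\alpha-\alpha')/2}\le1$. By Lemmas 8 and 9, the second term is $\prec\eta\rho$. ∎

Let $\alpha_j=2^{-j-1}$. By Lemma 7, $U\prec\eta$ in $C^{\alpha_0}(\Omega_{W_0})$, with the subspace $\{0\}$. Lemma 12 and the bound on $Z^b$ give $U\prec\rho_j$ in $C^{\alpha_j}(\Omega_{W_j})$, where

$$\rho_0=\eta,\qquad\rho_{j+1}=\eta^{1/2}\rho_j+W_0^C\beta.$$

Since $\eta^{m/2}\le L^{-M}\le\beta$, we have $\rho_m\le W_0^C\beta$.

From now on let $W=W_m$. One more application of Lemma 12 gives

$$\nabla v-\nabla v^b\prec W_0^C\eta\beta\quad\text{in }L^\infty(\Omega_2). \tag{19}$$

This error is much smaller than the size $\beta$ of the noise.

The map $f\mapsto Jf(0)$ has norm at most $1$ on $L^1_\gamma$. Moreover $\nabla Jv(0)=-(1+e^{\gamma\tau})^{-1}\nabla\xi(\tau)$ is smaller than every power of $L$. So (19) provides a subspace $V\subset L^\infty(\Omega_2)$, with $\dim V\le(\log L)^{C_M}<n$, such that every admissible solution satisfies

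$$\operatorname{dist}\big(\nabla Jv^b(0),V\big)\le W_0^C\eta\beta. \tag{20}$$

### 4.6 The constraint on the noise

Choose $n$ disjoint cubes of side $1/n$ in $(-\frac12,\frac12)^{d-1}$, with centres $y_i$. Put

$$f_i=\mu(n(y-y_i))\,\phi(z),\qquad\Xi_i=\nabla\partial_zf_i-e\,\Delta f_i=(\nabla_y\partial_zf_i,\,-\Delta_yf_i).$$

The field $\Xi_i$ is compactly supported and divergence-free. It is the Stokes velocity for the force $(\Delta^2f_i)e$.

We have $(\Xi_i,\Xi_i)\asymp n^{7-d}$. By (15),

$$(\mathcal L\Xi_i,\Xi_i)=n^{5-d}\|\Delta_y\mu\|_{L^2}^2\,\mathcal D.$$

Since $\mathcal D\ge1/n$ and $\gamma=n^{-4}$, for large $L$

$$(\mathcal L\Xi_i,\Xi_i)\ge2\gamma\,(\Xi_i,\Xi_i). \tag{21}$$

Both quadratic forms are local. So (21) also holds for linear combinations of disjointly supported horizontal translates of the $\Xi_i$.

Since $\dim V<n$, there is a field $\Xi=\sum a_i\Xi_i$ with $(\Xi,\Xi)=1$ whose gradient is $L^2$-orthogonal to $V$. By (20), $|(Jv^b(0),\Xi)|\le W_0^C\eta\beta$.

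By (17), $Jv^b$ is obtained by applying $\mathcal G$ to the Stokes velocity of $(b\circ X)e$. Formula (16) at $t=0$ therefore gives

$$\Big|\int_0^\tau\!\!\int_{D^\circ}\Psi\;b\circ X\Big|\le W_0^C\eta\beta,\qquad\Psi(t)=e^{-\gamma t}\big(E(\tau-t)\Xi\big)_d. \tag{22}$$

Note that $\|\Psi(t)\|_{H^1}\le CW$.

**The constraint is nondegenerate.** Let $\varphi$ and $\Xi^{\rm per}$ be the $\lambda$-periodizations of $\sum a_i\Delta^2f_i$ and of $\Xi$. Then $\|\varphi\|_{C^1}\le W^C$. By the choice of the period of $D$, the restriction of $\Xi^{\rm per}$ to $D^\circ$ is the sum of the translates of $\Xi$ under a finite group of horizontal translations of $D$. Let $N_0$ be the order of this group. This restriction is the Stokes velocity of $\varphi e$ in $D$.

Define

$$\Phi(\nu)=\frac1{1+e^{-\tau(\nu-\gamma)}}\int_0^\tau e^{-\nu t}\,dt,\qquad\text{so that}\qquad\Phi(\mathcal L)=\int_0^\tau e^{-\gamma t}E(\tau-t)\,dt.$$

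The function $\Phi$ is positive on $\mathbb R$, and $\Phi(\nu)\ge1/(4\nu)$ for $\nu\ge\gamma$. Hence $\Phi(\mathcal L)\ge(\mathcal L-\gamma)/(4\|\mathcal L\|^2)$. Since $\mathcal L$ commutes with horizontal translations, (21) gives

$$\int_0^\tau\!\!\int_{D^\circ}\Psi\varphi=(\Phi(\mathcal L)\Xi,\Xi^{\rm per})=\frac1{N_0}(\Phi(\mathcal L)\Xi^{\rm per},\Xi^{\rm per})\ge\frac\gamma{4\|\mathcal L\|^2}\ge W^{-C}. \tag{23}$$

**From $b\circ X$ to $\zeta$.** Let $r=\eta^{1/5}$. Set $\Psi$ to zero within distance $2r$ of $\partial D^\circ$, and mollify in space at scale $r$. Call the result $\psi$, and extend it by zero in space and time. The $H^1$ bound and the embedding $H^1\subset L^6$ give

$$\|\psi(t)-\Psi(t)\|_{L^2(D^\circ)}\le W^Cr^{1/3},\qquad\|\psi(t)\|_{C^2}\le W^Cr^{-4},\qquad\|\psi(t)\|_{L^1}\le W^C.$$

Thus (23) holds for $\psi$, with a different $C$. Also (22) holds for $\psi$, with right side $W_0^C\eta^{1/15}\beta$.

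For a test function $\chi\in C_c^2(D^\circ)$, volume preservation and the equation for $b$ give

$$\int(b\circ X-b)\,\chi=\int b\,(\chi\circ X^{-1}-\chi),$$

$$\int(b-\zeta)(t)\,\chi=\int_0^t\!\!\int b\,(u\cdot\nabla\chi+\kappa\Delta\chi).$$

Take $\chi=\psi(t)$ for each fixed $t$, and then integrate in $t$. By Lemma 7 and $\kappa\le\eta$,

$$\Big|\iint\psi\,(b\circ X-\zeta)\Big|\le W_0^Cr^{-4}\eta\beta=W_0^C\eta^{1/5}\beta.$$

Consequently every admissible solution satisfies

$$\Big|\iint\psi\,\zeta\Big|\le W_0^C\eta^{1/15}\beta\le K^{-20}\beta.$$

Dividing $\psi$ and $\varphi$ by a suitable power $W^C$ gives (7) and preserves (8). This proves Proposition 5, and with it Theorems 1 and 2. ∎
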